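\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,a4wide}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}

\title{Courant's nodal theorem and splitting of eigenvalues\\ for the $p$-Laplacian in generic domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Courant's theorem states that a $k$-th eigenfunction of the Laplacian has at most $k$ nodal domains. For the $p$-Laplacian, where unique continuation is unavailable, the known general bound is $2k-2$. We prove the bound $k$ for almost every smooth domain, for all $k$, all $p>1$, and in all dimensions. We also show that in almost every domain the Lusternik--Schnirelmann eigenvalues are pairwise distinct and, if $p>3/2$, the second eigenfunction is unique up to a factor.
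\end{abstract}

\section{Introduction}

Let $p>1$, and let $\Omega\subset\R^N$, $N\ge2$, be a bounded domain of class $C^m$ with an integer $m\ge3$. We study the eigenvalue problem
\begin{equation}\label{E}
\left\{
\begin{aligned}
-\Delta_p u&=\lambda|u|^{p-2}u&&\text{in }\Omega,\\
u&=0&&\text{on }\partial\Omega,
\end{aligned}
\right.
\end{equation}
where $\Delta_pu:=\dv(|\nabla u|^{p-2}\nabla u)$. Write $\|\cdot\|$ for the $L^p$-norm, $R(w):=\|\nabla w\|^p/\|w\|^p$, and $S:=\{w\in W_0^{1,p}(\Omega):\|w\|=1\}$. The \textit{Lusternik--Schnirelmann eigenvalues} of \eqref{E} are
$$
\lambda_k(\Omega):=\inf\Big\{\max_{A}R:~A\subset S\text{ is compact, symmetric, and of genus at least }k\Big\}.
$$
There are no eigenvalues between $\lambda_1$ and $\lambda_2$, \cite{AT}. An eigenfunction associated with $\lambda_2$ has one positive and one negative \textit{nodal domain}, that is, connected component of $\{u\ne0\}$, \cite{CDG}. Eigenfunctions in $S$ with bounded eigenvalues form a bounded subset of $C^{1,\gamma}(\overline\Omega)$ for some $\gamma\in(0,1)$, \cite{Lieb}.

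Two classical results for $p=2$ are the theorem of Courant and the theorem of Micheletti \cite{Mi} and Uhlenbeck \cite{U}:
\begin{enumerate}[leftmargin=4em]
\item[$(\mathcal C)$] an eigenfunction associated with $\lambda_k$ has at most $k$ nodal domains;
\item[$(\mathcal S)$] in a generic domain, $\lambda_1<\lambda_2<\lambda_3<\dots$
\end{enumerate}
Their usual proofs rely on unique continuation. For equations of $p$-Laplace type, this property has been obtained in the plane and under axial symmetry, see \cite{Me1,Me2}, but it is an open problem for $N\ge3$.

Dr\'abek \& Robinson \cite{DR} showed that unique continuation would imply $(\mathcal C)$ for every $p$, and they proved the unconditional bound $2k-2$ for $k\ge2$. We refer to \cite{B} for a recent account and for asymptotic bounds of Pleijel type. The result closest to $(\mathcal S)$ is due to Fern\'andez Bonder, Pinasco \& Salort \cite{FPS}. If the Laplacian in $\Omega$ has simple spectrum, then below any level $\Lambda$ the spectrum of \eqref{E} consists of finitely many simple eigenvalues $\lambda_1<\lambda_2<\dots$, provided $|p-2|<\delta(\Lambda,\Omega)$. The number $\delta$ is not explicit, and for a fixed $p\ne2$ the result concerns only a bounded part of the spectrum.

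\medskip
Our purpose is to establish $(\mathcal C)$ and $(\mathcal S)$ in generic domains with no restriction on $p$, $N$, or $k$. To cover other definitions of the variational eigenvalues as well, we use the optimal partition values
$$
L_k(\Omega):=\inf\Big\{\max_{1\le i\le k}R(w_i):~w_i\in W_0^{1,p}(\Omega)\setminus\{0\},~w_iw_j=0\text{ a.e.\ for }i\ne j\Big\}.
$$
Since $R\le\max_iR(w_i)$ on the span of $w_1,\dots,w_k$, we have $\lambda_k\le L_k$. The same inequality holds for the eigenvalues defined by the cohomological index, or by odd images of spheres as in \cite{DR}.

Let $\mathcal X$ be the closure of $C_c^\infty(\R^N;\R^N)$ in the $C^m$-norm, and set
$$
\mathcal U:=\{\theta\in\mathcal X:~\sup|D\theta|<1\},\qquad \Omega_\theta:=(I+\theta)(\Omega).
$$
A Borel subset of $\mathcal X$ is \textit{Gaussian null} if every nondegenerate Gaussian measure vanishes on it. Such a set has empty interior.

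\begin{thm}\label{thm:1}
Let $p>1$. There is a meagre and Gaussian null set $\mathcal E\subset\mathcal U$ such that the following assertions hold in $\Omega_\theta$ for every $\theta\in\mathcal U\setminus\mathcal E$:
\begin{enumerate}[label={\rm(\roman*)}]
\item For every $k$, any eigenfunction with eigenvalue $\lambda\le L_k$ has at most $k$ nodal domains. In particular, $(\mathcal C)$ is valid.
\item $\lambda_k<\lambda_{k+1}$ for every $k$.
\item If $p>3/2$, then all eigenfunctions associated with $\lambda_2$ are proportional.
\end{enumerate}
\end{thm}

For $p\ne2$, the strict inequalities in (ii) do not by themselves give uniqueness of eigenfunctions, so (iii) is a separate statement. We do not prove $(\mathcal C)$ for \textit{every} domain.

Theorem \ref{thm:1} follows from a criterion which applies to an individual domain. Let $F$ be $\lambda_k$ or $L_k$. We call $F$ \textit{differentiable at} $\Omega$ if the two-sided derivative
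$$
F'(X):=\frac{d}{dt}F\big((I+tX)(\Omega)\big)\Big|_{t=0}
$$
exists for all $X\in C_c^\infty(\R^N;\R^N)$ and is linear in $X$.

\begin{thm}\label{thm:2}
Let $p>1$ and $k\ge1$.
\begin{enumerate}[label={\rm(\roman*)}]
\item If $L_k$ is differentiable at $\Omega$, then any eigenfunction with eigenvalue $\lambda\le L_k$ has at most $k$ nodal domains.
\item If $\lambda_k$ is differentiable at $\Omega$, then $\lambda_k<\lambda_{k+1}$.
\item If $p>3/2$ and $\lambda_2$ is differentiable at $\Omega$, then all second eigenfunctions are proportional.
\end{enumerate}
\end{thm}

The idea behind (i) and (ii) is that a spare nodal domain, or a spare unit of genus, allows us to impose one constraint without raising the energy. We choose the constraint so that the test functions do not feel a deformation of $\Omega$ near a given boundary point. Since this can be done at every boundary point, the derivative must vanish, which is incompatible with scaling. Almost everywhere differentiability of minimax values is a well-known tool, going back to Struwe \cite{St}; see also \cite{MNS} for its use in generic statements.

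For (iii) we need the following substitute for unique continuation, which holds in every domain. Here $\nu$ is the outward unit normal.

\begin{prop}\label{prop:1}
Let $p>3/2$. If $u$ and $v$ are second eigenfunctions with $|\partial_\nu u|=|\partial_\nu v|$ on $\partial\Omega$, then $v=\pm u$.
\end{prop}

Section \ref{sec:prop} deals with the dependence of $\lambda_k$ and $L_k$ on the domain. Section \ref{sec:aux} contains the facts on the set $\{\nabla u\ne0\}$ which are needed for the second eigenvalue. The main results are proved in Section \ref{sec:proofs}, and Section \ref{sec:disc} collects a few remarks.

\section{Some properties of $\lambda_k$ and $L_k$}\label{sec:prop}

For $X\in C_c^1(\R^N;\R^N)$, $w\in W_0^{1,p}(\Omega)\setminus\{0\}$, and small $|t|$, put $w_t:=w\circ(I+tX)^{-1}$. A change of variables gives
\begin{equation}\label{eq:change}
\|\nabla w_t\|^p=\int_\Omega|(I+tDX)^{-T}\nabla w|^p\det(I+tDX)\,dx,\qquad
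\|w_t\|^p=\int_\Omega|w|^p\det(I+tDX)\,dx.
\end{equation}
Define
$$
B_\lambda(w,X):=\int_\Omega\Big(p|\nabla w|^{p-2}\langle DX\nabla w,\nabla w\rangle-(|\nabla w|^p-\lambda|w|^p)\dv X\Big)dx,
\qquad J(w,X):=\frac{B_{R(w)}(w,X)}{\|w\|^p}.
$$
By \eqref{eq:change} and the homogeneity of the integrands,
\begin{equation}\label{eq:exp}
|R(w_t)-R(w)+tJ(w,X)|\le C_Xt^2R(w),\qquad |J(w,X)|\le C_XR(w).
\end{equation}
Moreover, $J(\cdot,X)$ is continuous on $S$. If $u$ solves \eqref{E}, then the Pucci--Serrin identity, proved for $C^1(\overline\Omega)$-solutions in \cite{DMS}, reads
\begin{equation}\label{eq:PS}
B_\lambda(u,X)=(p-1)\int_{\partial\Omega}|\partial_\nu u|^p\langle X,\nu\rangle\,d\sigma .
\end{equation}
Taking $X(x)=x$ on $\overline\Omega$, we see that $\partial_\nu u\not\equiv0$ for every eigenfunction $u$.

\begin{lemma}\label{lem:F}
Let $F$ be $\lambda_k$ or $L_k$.
\begin{enumerate}[label={\rm(\roman*)}]
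\item $\theta\mapsto F(\Omega_\theta)$ is locally Lipschitz in $\mathcal U$, and $F$ is differentiable at $\Omega_\theta$ for all $\theta$ outside a Gaussian null set.
\item If $F$ is differentiable at $\Omega$, then $F'(X)$ depends only on the values of $X$ near $\partial\Omega$.
\item If $F$ is differentiable at $\Omega$, then there are $z\in\partial\Omega$ and $\eps_0>0$ such that every neighbourhood of $z$ contains the support of a smooth field $X$ with
\begin{equation}\label{eq:active}
|F'(X)|>\eps_0\int_{\partial\Omega}|X|\,d\sigma .
\end{equation}
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Composition with $(I+\theta)\circ(I+\theta')^{-1}$ is an isomorphism of $W_0^{1,p}(\Omega_\theta)$ onto $W_0^{1,p}(\Omega_{\theta'})$. It preserves the genus and the relations $w_iw_j=0$, and it changes $R$ by a factor $1+O(\|\theta-\theta'\|_{C^1})$, locally uniformly in $\mathcal U$. This gives the Lipschitz property.

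A locally Lipschitz function on an open subset of a separable Banach space is G\^ateaux differentiable outside a Gaussian null set, \cite{P}. It remains to note that $(I+tX)(\Omega_\theta)=\Omega_{\theta+tX\circ(I+\theta)}$.

(ii) If $X$ vanishes near $\partial\Omega$, then $(I+tX)(\Omega)=\Omega$ for small $|t|$. The claim follows by linearity.

(iii) Choose $\eps_0>0$ with $\eps_0\int_{\partial\Omega}|x|\,d\sigma<pF(\Omega)$. Suppose that every boundary point has a neighbourhood in which no field satisfies \eqref{eq:active}. Take finitely many smooth $\chi_j\ge0$, each supported in such a neighbourhood, with $\sum_j\chi_j=1$ near $\partial\Omega$. By (ii) and the scaling $F(s\Omega)=s^{-p}F(\Omega)$,
$$
pF(\Omega)=\Big|\sum_jF'(\chi_jx)\Big|\le\eps_0\int_{\partial\Omega}|x|\,d\sigma,
$$
a contradiction.
\end{proof}

\section{Auxiliary results}\label{sec:aux}

Near a point of $\overline\Omega$ at which $\nabla u\ne0$, the equation in \eqref{E} is uniformly elliptic and its right-hand side is H\"older continuous. By Schauder theory, $u$ is of class $C^2$ there, up to the boundary. We first record that unique continuation holds at such points.

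\begin{lemma}\label{lem:uc}
Let $u,v$ be eigenfunctions with the same eigenvalue, and let $x_0\in\overline\Omega$ satisfy $\nabla u(x_0)\ne0$. Assume one of the following:
\begin{enumerate}[label={\rm(\alph*)}]
\item $x_0\in\Omega$ lies in the closure of an open set on which $u=v$;
\item $x_0\in\partial\Omega$ and $\partial_\nu u=\partial_\nu v$ near $x_0$.
\end{enumerate}
Then $u=v$ near $x_0$.
\end{lemma}
\begin{proof}
In both cases $u(x_0)=v(x_0)$ and $\nabla u(x_0)=\nabla v(x_0)$, and we may assume that $\partial_Nu(x_0)>0$. We use the partial hodograph transform. Define $C^2$-functions $h_u,h_v$ by
$$
u(x',h_u(x',s))=s=v(x',h_v(x',s)).
$$
They are defined in a common small ball in case (a), and in a common half-ball with flat face in $\{s=0\}$ in case (b). We have $\nabla u=(-\nabla_{x'}h_u,1)/\partial_sh_u$ and $-D^2u=P^TD^2h_u\,P/\partial_sh_u$, where $P$ is the Jacobian matrix of $x\mapsto(x',u(x))$. Thus, both $h_u$ and $h_v$ solve one equation of the form
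$$
\sum_{i,j}a_{ij}(\nabla h)\,\partial_{ij}h=\lambda|s|^{p-2}s
$$
with a smooth positive definite matrix $(a_{ij})$. Their difference $g$ satisfies
$$
\Big|\sum_{i,j}a_{ij}(\nabla h_u)\,\partial_{ij}g\Big|\le C|\nabla g|,
$$
and the coefficients on the left are Lipschitz.

In case (a), $g$ vanishes on an open set. In case (b), $g$ and $\nabla g$ vanish on the flat face. We then extend $g$ by zero and the coefficients evenly, and obtain a $W^{2,\infty}$-solution of the same inequality in a ball. In both cases $g\equiv0$ by the unique continuation theorem for elliptic operators with Lipschitz leading coefficients, \cite[Section 17.2]{H}.
\end{proof}

To apply this lemma globally, we have to exclude components of $\{\nabla u\ne0\}$ which are entirely surrounded by critical points. The next lemma shows that such a component can be translated at almost no cost.

\begin{lemma}\label{lem:cut}
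Let $p>1$, let $u$ be an eigenfunction with eigenvalue $\lambda$, and let $G$ be a component of $\{x\in\Omega:\nabla u(x)\ne0\}$ with $\nabla u=0$ on $\partial G$. Then there are $\eta_\eps\in C_c^1(G)$ such that $0\le\eta_\eps\le1$, $\eta_\eps=1$ on $G\cap\{|\nabla u|\ge2\eps\}$, and, as $\eps\to0$,
\begin{equation}\label{eq:cut}
\int_\Omega|\nabla u|^p|\nabla\eta_\eps|^2\,dx\to0,\qquad B_\lambda(u^+,\eta_\eps e_j)\to0,\quad j=1,\dots,N.
\end{equation}
Here and below, $u^+:=\max\{u,0\}$ and $u^-:=\min\{u,0\}$.
\end{lemma}
\begin{proof}
Let $\zeta$ be smooth and nondecreasing, with $\zeta=0$ on $[0,1]$ and $\zeta=1$ on $[2,\infty)$. Set $\eta_\eps:=\zeta(|\nabla u|/\eps)$ in $G$ and $\eta_\eps:=0$ elsewhere. Since $\nabla u=0$ on $\partial G$, we have $\eta_\eps\in C_c^1(G)$.

Differentiating the equation in $G$, we get
$$
\int_G\langle A\nabla\partial_iu,\nabla\psi\rangle\,dx=\lambda(p-1)\int_G|u|^{p-2}\partial_iu\,\psi\,dx,\qquad\psi\in C_c^1(G),
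$$
where $A:=|\nabla u|^{p-2}I+(p-2)|\nabla u|^{p-4}\nabla u\otimes\nabla u$. Take $\psi=\eta_\eps\partial_iu$ and sum over $i$. The terms containing $\nabla\eta_\eps$ add up to $|\nabla u|\langle A\nabla|\nabla u|,\nabla\eta_\eps\rangle\ge0$. Letting $\eps\to0$, we obtain
$$
\int_G|\nabla u|^{p-2}|D^2u|^2\,dx\le C\int_\Omega|u|^{p-2}|\nabla u|^2\,dx.
$$
The right-hand side is clearly finite if $p\ge2$. If $p<2$, we test \eqref{E} with $(|u|+\delta)^{p-2}u$ and let $\delta\to0$. This gives $\int_\Omega|u|^{p-2}|\nabla u|^p\,dx<\infty$, which suffices because $\nabla u$ is bounded. Consequently,
$$
\omega_\eps:=\int_{G\cap\{|\nabla u|\le2\eps\}}|\nabla u|^{p-2}|D^2u|^2\,dx\to0.
$$
We have $|\nabla u||\nabla\eta_\eps|\le C|D^2u|$ in $G$, and $\nabla\eta_\eps=0$ where $|\nabla u|>2\eps$. Hence the first integral in \eqref{eq:cut} is at most $C\omega_\eps$.

By the Cauchy--Schwarz inequality, the gradient terms in $B_\lambda(u^+,\eta_\eps e_j)$ tend to zero. The remaining term is $\lambda\int_\Omega f\,\partial_j\eta_\eps\,dx$, where $f:=(u^+)^p\in C^1(\overline\Omega)$. Fix $l\ne j$. Integration by parts, first for smooth approximations of $f$, yields
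$$
\int_\Omega f\,\partial_j\eta_\eps\,dx=\int_\Omega x_l\,(\partial_l\eta_\eps\,\partial_jf-\partial_j\eta_\eps\,\partial_lf)\,dx.
$$
Since $|\nabla f|\le p|u|^{p-1}|\nabla u|$, and $\lambda|u|^{p-1}=|\Delta_pu|\le C|\nabla u|^{p-2}|D^2u|$ in $G$, this integral is also $O(\omega_\eps)$.
\end{proof}

The following lemma allows us to transfer energy between the two nodal domains of a second eigenfunction.

\begin{lemma}\label{lem:Y}
Let $p>1$, and let $u$ be a second eigenfunction. There are $x_0\in\Omega$ with $u(x_0)=0$, a closed ball in $\Omega\cap\{\nabla u\ne0\}$ centred at $x_0$, and a smooth field $Y$ supported in the interior of this ball, such that
$$
B_{\lambda_2}(u^+,Y)=1,\qquad B_{\lambda_2}(u^-,Y)=-1.
$$
\end{lemma}
\begin{proof}
There is an open ball in $\{u>0\}$ whose boundary contains a zero $x_0\in\Omega$ of $u$. By the Hopf lemma \cite{V}, $\nabla u(x_0)\ne0$. Thus, near $x_0$, the zero set is a $C^2$-hypersurface $\Gamma$. For $Y$ supported near $x_0$, the divergence theorem and the equation give
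$$
B_{\lambda_2}(u^\pm,Y)=\mp(p-1)\int_\Gamma|\nabla u|^{p-1}\langle Y,\nabla u\rangle\,d\sigma,
$$
and the claim follows.
\end{proof}

We now exclude the components from Lemma \ref{lem:cut}. For radial solutions, related translation arguments were used in \cite{AP,ADS}.

\begin{lemma}\label{lem:reach}
Let $p>3/2$, and let $u$ be a second eigenfunction. Then the closure of every component $G$ of $\{x\in\Omega:\nabla u(x)\ne0\}$ contains a point of $\partial\Omega$ at which $\nabla u\ne0$.
\end{lemma}
\begin{proof}
Write $\lambda=\lambda_2$ and $H(w):=\|\nabla w\|^p-\lambda\|w\|^p$. We will use that
\begin{equation}\label{eq:DS}
|\nabla u|^{p-2}\in L^1_{\rm loc}(\{u\ne0\}).
\end{equation}
This is trivial for $p\ge2$. For $p<2$ it follows from the estimate of Damascelli \& Sciunzi \cite{DS}, in its local form \cite{Sc}: if $u$ is a $C^1$-solution of $-\Delta_pu=f$ with $f$ locally Lipschitz and positive, then $|\nabla u|^{-\tau}\in L^1_{\rm loc}$ for all $0\le\tau<p-1$. We apply it to $\pm u$ with $\tau=2-p$, which is admissible since $p>3/2$.

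\textit{Step 1.} We derive a second order condition. Let $\phi\in C_c^1(\{u\ne0\})$, and let $X\in C_c^1(\Omega;\R^N)$ satisfy $B_\lambda(u^+,X)=0$. By \eqref{eq:PS}, $B_\lambda(u^-,X)=0$ as well. With $Y$ from Lemma \ref{lem:Y} and $s\in\R$, set
$$
w(t):=(u+t\phi)\circ(I+tX+t^2sY)^{-1}\in W_0^{1,p}(\Omega).
$$
For small $|t|$, the function $u+t\phi$ has the same sign as $u$. We change variables as in \eqref{eq:change} and expand in $t$. After division by $t^2$, the remainder of the first order Taylor expansion of the integrand is bounded by $C(1+|\nabla u|^{p-2}|\nabla\phi|^2)$, which is integrable by \eqref{eq:DS}. The terms of order $t$ vanish, by the equation and the condition on $X$. Dominated convergence therefore gives
$$
H(w(t)^\pm)=t^2(q_\pm\mp s)+o(t^2),
$$
where $q_\pm$ is the integral over $\{\pm u>0\}$ of the $t^2$-coefficient of
$$
\big(|(I+tDX)^{-T}(\nabla u+t\nabla\phi)|^p-\lambda|u+t\phi|^p\big)\det(I+tDX).
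$$
If $q_++q_-<0$, then the choice $s=(q_+-q_-)/2$ gives $R(w(t)^\pm)<\lambda_2$ for small $t\ne0$. This contradicts $\lambda_2\le L_2$. Hence
\begin{equation}\label{eq:stab}
0\le q_++q_-=Q_2(X)+Q_1(X,\phi)+Q_0(\phi),
\end{equation}
where $Q_2$ and $Q_0$ are quadratic and $Q_1$ is bilinear. Denoting by $\sigma_2(M)$ the $t^2$-coefficient of $\det(I+tM)$, we have
\begin{align}
\label{eq:Q2}
\Big|Q_2(X)+\lambda\int_\Omega|u|^p\sigma_2(DX)\,dx\Big|&\le C\int_\Omega|\nabla u|^p|DX|^2\,dx,\\
\label{eq:Q1}
\Big|Q_1(X,\phi)+p\lambda\int_\Omega|u|^{p-2}u\,\phi\,\dv X\,dx\Big|&\le C\int_\Omega|\nabla u|^{p-1}|\nabla\phi||DX|\,dx.
\end{align}

\textit{Step 2.} Suppose that the assertion fails for some $G$. Since $\nabla u=0$ on $\partial G\cap\Omega$, we then have $\nabla u=0$ on all of $\partial G$. With $\eta_\eps$ from Lemma \ref{lem:cut}, put
$$
X_\eps:=\eta_\eps e_j-s_\eps Y,\qquad s_\eps:=B_\lambda(u^+,\eta_\eps e_j)\to0.
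$$
Then $B_\lambda(u^+,X_\eps)=0$ and $\int_\Omega|\nabla u|^p|DX_\eps|^2\,dx\to0$. For small $\eps$, $\nabla\eta_\eps$ vanishes on $\supp Y$. Since $D(\eta_\eps e_j)$ has rank at most one, it follows that $\sigma_2(DX_\eps)=s_\eps^2\sigma_2(DY)$. Thus $Q_2(X_\eps)\to0$ by \eqref{eq:Q2}.

Applying \eqref{eq:stab} to all multiples of $\phi$, we get $Q_1(X_\eps,\phi)^2\le4Q_2(X_\eps)Q_0(\phi)\to0$. The right-hand side of \eqref{eq:Q1} also tends to zero, by the Cauchy--Schwarz inequality and \eqref{eq:DS}. Therefore, with $\psi:=|u|^{p-2}u\,\phi$,
$$
\int_G\partial_j\psi\,dx=-\lim_{\eps\to0}\int_\Omega\psi\,\partial_j\eta_\eps\,dx=0.
$$
Here $j$ and $\psi\in C_c^1(\{u\ne0\})$ are arbitrary. Hence the characteristic function of $G$ is a.e.\ constant in each of the two nodal domains.

\textit{Step 3.} By Step 2, a nodal domain which meets $G$ meets no other component of $\{\nabla u\ne0\}$, since these components are open. The set $G$ meets at least one nodal domain, while the component containing the point $x_0$ of Lemma \ref{lem:Y} meets both. So this component is $G$, and there are no others. Then $\nabla u=0$ on $\partial\Omega$, which contradicts \eqref{eq:PS}.
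\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

We begin with assertions (i) and (ii) of Theorem \ref{thm:2}, which use only Section \ref{sec:prop}. Then we treat the second eigenvalue, and we conclude with Theorem \ref{thm:1}.

\begin{proof}[Proof of Theorem \ref{thm:2} (i)]
Suppose that an eigenfunction $u$ with eigenvalue $\lambda\le L_k$ has distinct nodal domains $D_1,\dots,D_{k+1}$. Let $u_i$ be equal to $u$ in $D_i$ and to zero elsewhere. Each $u_i$ is Lipschitz and belongs to $W_0^{1,p}(\Omega)$, and testing \eqref{E} with $u_i$ gives $R(u_i)=\lambda$. In particular, $L_k=\lambda$.

Let $\mathcal I\subset\{1,\dots,k+1\}$ have $k$ elements. The functions $(u_i)_t$, $i\in\mathcal I$, are admissible for $L_k((I+tX)(\Omega))$. Using \eqref{eq:exp} with both signs of $t$, we get
\begin{equation}\label{eq:Lk}
|L_k'(X)|\le\max_{i\in\mathcal I}|J(u_i,X)|.
\end{equation}
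Let $z$ and $\eps_0$ be given by Lemma \ref{lem:F} (iii) for $F=L_k$.

Assume first that $\nabla u(z)\ne0$. Then $z$ has a neighbourhood $U$ such that $U\cap\Omega$ lies in a single nodal domain. We can thus choose $\mathcal I$ so that $u_i=0$ in $U$ for all $i\in\mathcal I$. By \eqref{eq:Lk}, $L_k'(X)=0$ for every $X$ supported in $U$, contrary to \eqref{eq:active}.

Assume now that $\nabla u(z)=0$. Given $\eps>0$, take a neighbourhood $U$ of $z$ with $|u|+|\nabla u|\le\eps$ in $U\cap\Omega$, and let $X$ be supported in $U$. Let $\rho_\delta$ be a smooth cut-off function which equals $1$ near $\partial\Omega$, vanishes outside the $\delta$-neighbourhood of $\partial\Omega$, and satisfies $0\le\rho_\delta\le1$ and $|\nabla\rho_\delta|\le C/\delta$. Lemma \ref{lem:F} (ii) and \eqref{eq:Lk} give
$$
|L_k'(X)|=|L_k'(\rho_\delta X)|\le C\eps^p\int_{\{x\in\Omega:\,\dist(x,\partial\Omega)<\delta\}}\Big(|DX|+\frac{|X|}{\delta}\Big)dx,
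$$
where $C$ does not depend on $\eps$, $\delta$, or $X$. Letting $\delta\to0$, we obtain $|L_k'(X)|\le C\eps^p\int_{\partial\Omega}|X|\,d\sigma$. For small $\eps$ this again contradicts \eqref{eq:active}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:2} (ii)]
Suppose that $c:=\lambda_k=\lambda_{k+1}$. Let $K\subset S$ be the set of normalized eigenfunctions with eigenvalue $c$. It is compact in $C^1(\overline\Omega)$, so the topologies of $C^1(\overline\Omega)$ and $W_0^{1,p}(\Omega)$ agree on $K$. Distances below are taken in $W_0^{1,p}(\Omega)$.

\textit{Step 1.} We choose a constraint. Let $z$ and $\eps_0$ be given by Lemma \ref{lem:F} (iii) for $F=\lambda_k$, and fix $\eps>0$ with $(p-1)\eps^p\le\eps_0$. By equicontinuity, $z$ has a neighbourhood $U$ such that $|\partial_\nu u-\partial_\nu u(z)|\le\eps$ on $U\cap\partial\Omega$ for all $u\in K$. Take $X$ supported in $U$ which satisfies \eqref{eq:active}, and a number $M$ with
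\begin{equation}\label{eq:M}
\eps_0\int_{\partial\Omega}|X|\,d\sigma<M<|\lambda_k'(X)|.
\end{equation}
Extend the map $u\mapsto\partial_\nu u(z)$ from $K$ to an odd continuous function $g:S\to\R$, using Tietze's theorem and taking the odd part. If $u\in K$ and $g(u)=0$, then $|J(u,X)|<M$ by \eqref{eq:PS}. Since $K$ is compact, there is $r>0$ such that
\begin{equation}\label{eq:near}
w\in S,\quad g(w)=0,\quad\dist(w,K)\le2r\qquad\Longrightarrow\qquad|J(w,X)|\le M.
\end{equation}

\textit{Step 2.} There are $\delta>0$ and an odd continuous map $\Phi:S\to S$ such that $R\circ\Phi\le R$ and
\begin{equation}\label{eq:def}
R(w)\le c+\delta\qquad\Longrightarrow\qquad R(\Phi(w))\le c-\delta\quad\text{or}\quad\dist(\Phi(w),K)\le2r.
\end{equation}
Indeed, $R$ is even, $0$-homogeneous, of class $C^1$ away from the origin, and it satisfies the Palais--Smale condition on $S$. Hence, for small $\kappa>0$, the norm of $R'$ is bounded away from zero in the $\kappa$-neighbourhood of the set
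$$
\{w\in S:~|R(w)-c|\le\kappa,~\dist(w,K)\ge r\}.
$$
We apply the quantitative deformation lemma \cite[Lemma 2.3]{W} to this set, with an odd pseudo-gradient field, and project radially onto $S$. The parameters can be chosen so that no point moves by more than $r$. This gives \eqref{eq:def}.

\textit{Step 3.} Let $t\ne0$ be small. Since $\lambda_{k+1}=c$, there is a compact symmetric set $A\subset S$ of genus at least $k+1$ with $\max_AR\le c+t^2$. Put
$$
A':=\{w\in\Phi(A):~g(w)=0\}.
$$
This set has genus at least $k$. Otherwise, an odd continuous map $A'\to\R^{k-1}\setminus\{0\}$ would extend to an odd continuous map $h:\Phi(A)\to\R^{k-1}$, and $(h,g)\circ\Phi$ would map $A$ into $\R^k\setminus\{0\}$.

Let $w\in A'$. If $R(w)\le c-\delta$, then $R(w_t)\le c$ by \eqref{eq:exp}, provided $|t|$ is small. Otherwise, \eqref{eq:def} and \eqref{eq:near} give $|J(w,X)|\le M$, and so $R(w_t)\le c+M|t|+Ct^2$. The map $w\mapsto w_t/\|w_t\|$ is odd and continuous. Therefore,
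$$
\lambda_k\big((I+tX)(\Omega)\big)\le\lambda_k(\Omega)+M|t|+Ct^2
$$
for both signs of $t$. Hence $|\lambda_k'(X)|\le M$, which contradicts \eqref{eq:M}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:1}]
Let $G$ be a component of $\{x\in\Omega:\nabla u(x)\ne0\}$. By Lemma \ref{lem:reach}, there is $z\in\overline G\cap\partial\Omega$ with $\nabla u(z)\ne0$. Near $z$ we have $\partial_\nu u=\alpha\,\partial_\nu v$ with a constant $\alpha\in\{-1,1\}$. By Lemma \ref{lem:uc}, the interior of $\{x\in G:u(x)=\alpha v(x)\}$ is nonempty and relatively closed in $G$. Thus $u=\alpha v$ in $G$.

It follows that $|u|=|v|$ on $\{\nabla u\ne0\}$. By the equation, $u$ is not a nonzero constant on any open set. Hence, by continuity, $|u|=|v|$ on $\{u\ne0\}$. Exchanging the roles of $u$ and $v$, we get $|u|=|v|$ in $\Omega$. So $u$ and $v$ have the same two nodal domains, and since both functions change sign, $v=\pm u$.
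\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:2} (iii)]
Let $u\in S$ be a second eigenfunction, let $Y$ be given by Lemma \ref{lem:Y}, and let $X\in C_c^\infty(\R^N;\R^N)$. We have $R(u^\pm)=\lambda_2$ and
$$
J(u,\cdot)=\|u^+\|^pJ(u^+,\cdot)+\|u^-\|^pJ(u^-,\cdot),\qquad J(u,Y)=0.
$$
Choose $s$ with $J(u^+,X+sY)=J(u,X)$. Then $J(u^-,X+sY)=J(u,X)$ as well. For small $|t|$, the diffeomorphisms $I+t(X+sY)$ and $I+tX$ agree outside $\Omega$, so they map $\Omega$ onto the same domain. From $\lambda_2\le L_2$ and \eqref{eq:exp} we get
$$
\lambda_2\big((I+tX)(\Omega)\big)\le\lambda_2(\Omega)-tJ(u,X)+Ct^2
$$
for both signs of $t$. By differentiability and \eqref{eq:PS},
$$
\lambda_2'(X)=-(p-1)\int_{\partial\Omega}|\partial_\nu u|^p\langle X,\nu\rangle\,d\sigma .
$$
The left-hand side does not depend on $u$. Hence $|\partial_\nu u|$ is the same for all second eigenfunctions in $S$, and Proposition \ref{prop:1} applies.
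\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1}]
Let $\mathcal E$ be the set of $\theta\in\mathcal U$ for which one of the assertions fails. By Theorem \ref{thm:2} and Lemma \ref{lem:F} (i), $\mathcal E$ is contained in a Gaussian null set. In particular, it has empty interior. It is therefore enough to show that $\mathcal E$ is a countable union of relatively closed subsets of $\mathcal U$.

We use the following compactness property. Let $\theta_j\to\theta$ in $\mathcal U$, and let $u_j$ be normalized eigenfunctions in $\Omega_{\theta_j}$ with bounded eigenvalues. The $C^{1,\gamma}$-estimates are uniform in $j$. Thus the zero extensions of $u_j$ are uniformly Lipschitz, and a subsequence converges uniformly to a normalized eigenfunction $u$ in $\Omega_\theta$, with convergence of the eigenvalues.

The sets $\{\theta:\lambda_k(\Omega_\theta)=\lambda_{k+1}(\Omega_\theta)\}$ are closed by continuity. By the compactness property, so is the set of $\theta$ for which there are normalized second eigenfunctions $u,v$ with $\|u-v\|\ge1/n$ and $\|u+v\|\ge1/n$. These sets account for the failure of (ii) and (iii).

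Finally, let $\mathcal E_{k,n}$ be the set of $\theta$ for which a normalized eigenfunction with eigenvalue at most $L_k(\Omega_\theta)$ has $k+1$ nodal domains, on each of which its $L^p$-norm is at least $1/n$. These sets cover the failure of (i). Let $\theta_j\in\mathcal E_{k,n}$ converge to $\theta\in\mathcal U$, and let $u_j\to u$ be as above. Along a subsequence, the restrictions of $u_j$ to these nodal domains, extended by zero, converge uniformly to nonzero continuous functions $w_1,\dots,w_{k+1}$. They satisfy $w_i(w_i-u)=0$, and $w_iw_l=0$ for $i\ne l$. Hence the sets $\{w_i\ne0\}$ are disjoint, nonempty, open and relatively closed in $\{u\ne0\}$. So $u$ has at least $k+1$ nodal domains, and its eigenvalue is at most $L_k(\Omega_\theta)$. Thus the closure of $\mathcal E_{k,n}$ in $\mathcal U$ lies in $\mathcal E$, which finishes the proof.
\end{proof}

\section{Discussion}\label{sec:disc}

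We close with some comments on the scope of the results.
\begin{enumerate}
\item For $p\ne2$ and $N\ge3$, we do not know whether $(\mathcal C)$ holds in every domain. By Theorem \ref{thm:2}, a counterexample at the index $k$ can occur only in a domain at which $L_k$ is not differentiable. Assertions (ii) and (iii) of Theorem \ref{thm:1} do require an exceptional set, as the ball shows for $p=2$.
\item The proof of Theorem \ref{thm:2} (ii) uses two properties of the genus: it does not decrease under odd continuous maps, and it drops by at most one on the zero set of an odd continuous function. The proof therefore applies also to the eigenvalues defined by the cohomological index.
\item If $\Omega$ is convex and $\partial\Omega$ has positive curvature, then $\Omega_\theta$ is convex for small $\theta$. Hence the conclusions of Theorem \ref{thm:1} are generic among such convex domains as well.
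\item The assumption $p>3/2$ enters only through \eqref{eq:DS}. For $p\le3/2$, this integrability fails near the critical spheres of sign-changing radial eigenfunctions. We do not know whether Theorem \ref{thm:1} (iii) holds in this range, nor whether the eigenfunctions associated with $\lambda_k$, $k\ge3$, are generically unique up to a factor.
\end{enumerate}

\end{document}
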